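# Optimal inapproximability of graph compression and bicliques via polynomial-size quasi-random PCPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless P = NP, no polynomial-time algorithm distinguishes $n$-vertex graphs that have a DAG compression of size $n^{1+\varepsilon}$ from graphs that need size $n^{2-\varepsilon}$. The same reduction gives the optimal hardness factor $n^{1-\varepsilon}$ for Maximum Balanced Biclique and Maximum Edge Biclique, assuming only P ≠ NP. The main tool is a quasi-random PCP of polynomial size. It also shows that Densest $k$-Subgraph has no PTAS unless P = NP.

## 1. Introduction

A *DAG compression* of a directed graph $G$ consists of a DAG whose sinks are the vertices of $G$, together with *compression edges* between its nodes. Let $C(u)$ be the set of sinks reachable from $u$. The edge set of $G$ must be the union of the bicliques $C(u)\times C(v)$ over all compression edges $(u,v)$. The *size* is the number of arcs plus the number of compression edges.

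Basic graph algorithms run in time nearly linear in this size [1, 2]. Chudigiewitsch, Tantau and Winkler [2] proved that minimizing the size exactly is NP-hard. This leaves open the question that matters for applications: if a graph has a very small compression, can we find a moderately small one? We show that we cannot, by settling the approximability of bicliques.

### Previous results

* **Compression.** For DAG compression we know of no stated hardness result beyond [2]. For the closely related rectifier networks (OR-circuits), the hardness of biclique cover [3] and the Kronecker product bound of [4] can be combined to give a factor $n^{1/2-\varepsilon}$.
* **Bicliques.** Maximum Balanced Biclique and Maximum Edge Biclique are hard within $n^{\delta}$ for some $\delta>0$ if NP has no randomized subexponential algorithms [5, 6]. The factor $n^{1-\varepsilon}$ was known assuming NP ⊄ BPP together with the Small Set Expansion Hypothesis [7] or a strengthened Unique Games Conjecture [8]. To our knowledge, no constant factor was known under P ≠ NP. The recently announced proof of the Unique Games Conjecture [9] concerns the unstrengthened conjecture, and we do not use it.
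* **Quasi-random PCPs.** Khot's construction [5] has size $2^{N^\delta}$. A recent variant by Hair and Sahai [10] has size $\exp(2^{\tilde O(\sqrt{\log N})})$.
* **Densest $k$-Subgraph.** Hardness was known under subexponential-time or exponential-time assumptions [5, 11], or assuming the hardness of a cut gap problem [12].

### New results

**Theorem 1.** For every $\varepsilon>0$, a deterministic polynomial-time algorithm maps a 3-CNF formula $\varphi$ to a list of bipartite graphs, each with $n$ vertices per side and at least $n^2/2$ edges, such that:

* If $\varphi$ is satisfiable, some graph in the list is a union of at most $n^\varepsilon$ bicliques.
* If $\varphi$ is unsatisfiable, no graph in the list has a biclique with both sides of size at least $n^\varepsilon$.

**Corollary 2.** Unless P = NP, for every $\varepsilon>0$, none of the following can be approximated within $n^{1-\varepsilon}$ in polynomial time: minimum DAG compression, minimum rectifier network, Maximum Balanced Biclique, Maximum Edge Biclique.

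All four problems have trivial $O(n)$-approximations, so the exponent is optimal.

Let $\mathcal D$ be the distribution on $\mathbb F_2^d$ that gives $x$ probability $2^{-d}\bigl(1+\frac12(-1)^{x_1+\dots+x_d}\bigr)$.

**Theorem 3 (quasi-random PCP).** There is an absolute constant $d$ with the following property. For all $k\ge1$ and $\eta>0$, a deterministic polynomial-time algorithm maps $\varphi$ to a set $V$ with $|V|\ge|\varphi|$ and a multiset $E\subseteq V^d$. Each coordinate of a random $(v_1,\dots,v_d)\in E$ is uniform on $V$. Moreover:

* If $\varphi$ is satisfiable, there are $\pi_1,\dots,\pi_k:V\to\mathbb F_2$ such that the $k$ vectors $(\pi_i(v_1),\dots,\pi_i(v_d))$ are jointly $\eta$-close in total variation to $k$ independent samples of $\mathcal D$.
* If $\varphi$ is unsatisfiable, all $f_1,\dots,f_d:V\to[0,1]$ satisfy $\bigl|\mathbb E\prod_j f_j(v_j)-\prod_j\mathbb E f_j\bigr|\le\eta$.

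**Corollary 4.** Densest $k$-Subgraph has no PTAS unless P = NP.

### Approach and credit

Khot makes queries look independent by reading a polynomial through random points of a line or curve. The number of queries grows with the degree, and constant degree forces a superpolynomial proof.

We use polynomials of unbounded degree that are affine along $O(\log N)$ pseudorandom directions. Mao [13] built such functions from algebraic curves in order to construct high-dimensional expanders, and we take this idea from his work. Section 3 obtains them inside a Reed–Muller code by a Golod–Shafarevich-type count. Section 4 builds a locally testable code whose auxiliary tables also have constant degree along these directions. It uses a sum-check made only of translations. Section 5 converts this code into the PCP, and Section 6 amplifies the gap.

We also use standard ideas: sum-check, aggregation along curves, proof composition, gaps between rank one and high rank as in [14], and derandomized graph products [15, 16].

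## 2. Tools

Distances between functions are relative Hamming distances, and logarithms are binary. Besides the Schwartz–Zippel lemma and the Gilbert–Varshamov bound, we use the following results.

**(T1) Derandomized low-degree test** [17]. There is an absolute $\alpha>0$ with the following property. Let $S$ be a multiset in $\mathbb F^m$ on which every nontrivial additive character has average at most $\alpha/(m\log|\mathbb F|)$ in absolute value. Let $D\le|\mathbb F|/3$, $m\le\alpha|\mathbb F|/\log|\mathbb F|$ and $\varepsilon\le\alpha$. Suppose that $f:\mathbb F^m\to\mathbb F$ is on average $\varepsilon$-close to degree $D$ on a random line with direction in $S$. Then $f$ is $4\varepsilon$-close to a polynomial of total degree at most $mD$.

**(T2) Constant-degree test** [18]. Fix $D$ and let the field be sufficiently large. Query $f$ at $D+2$ distinct random points of a random line and check consistency with degree $D$. If this rejects with probability $\varepsilon$, then $f$ is $O_D(\varepsilon)$-close to total degree at most $D$.

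**(T3) Parallel repetition** [19]. Consider a two-player game in which, for each pair of questions, each answer of the first player is accepted with at most one answer of the second. If its value is at most $1-\varepsilon$, its $n$-fold repetition has value at most $(1-\varepsilon^2/16)^n$.

**(T4) Expander walks** [15, 20]. There is an absolute integer $c$ such that, for each $h\ge1$, one can efficiently construct $2^{ch}$-regular multigraphs of any order whose nontrivial normalized eigenvalues have absolute value at most $2^{-h}$. Prescribe sets of density at most $2^{-h}$ at $i$ positions of a random walk. The walk lies in all of them with probability at most $2^{-(h-1)i}$.

**(T5) Somewhere-condensers** [16, 21], in the form for sets. For all $\varepsilon,\alpha>0$ and large $n$, there are $O_{\varepsilon,\alpha}(1)$ efficiently computable maps $\{0,1\}^n\to\{0,1\}^m$, with $\Omega_{\varepsilon,\alpha}(n)\le m\le n$, such that every set of size at least $2^{\varepsilon n}$ has an image of size at least $2^{(1-\alpha)m}$ under one of them.

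## 3. Flat polynomials

Fix a constant $q=2^\rho\ge128$. By padding, assume that the size $N$ of $\varphi$ is large in terms of $q$. Polynomial time and size mean $N^{O_q(1)}$. In Sections 3 and 4, unsubscripted $O(\cdot)$ hides absolute constants.

Let $\mathbb F$ be a field of order $Q=q^\kappa$, where $4\mid\kappa$ and $\log^5N\le Q\le q^4\log^5N$.

A random vector $\delta$ in an $\mathbb F_q$-space $X$ is *spread* if $\Pr[\chi(\delta)=a]\le3/q$ for every nonzero $\mathbb F_q$-linear form $\chi$ and every $a$. A tuple of independent spread vectors is spread. For real-valued $f$ and uniform $x$,
$$\operatorname{Var}_{x,\delta}\bigl[\mathbb E_{c\in\mathbb F_q}f(x+c\delta)\bigr]\le(3/q)\operatorname{Var}f.\tag{1}$$
Indeed, averaging keeps exactly the Fourier characters with $\chi(\delta)=0$.

Given a spread distribution, call $f:X\to\mathbb F$ *flat* if $c\mapsto f(x+c\delta)$ has degree at most one on $\mathbb F_q$, for all $x$ and all possible $\delta$. Translates and linear combinations of flat functions are flat. Also,
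$$\text{a nonzero flat function vanishes on at most a }4/q\text{ fraction of }X.\tag{2}$$
To see this, let its support have density $\mu$. The probability that both $x$ and $x+c\delta$ lie in the support is at least $\mu(1-1/q)$ by flatness. By (1) it is at most $\mu^2+3\mu/q$.

Write $\Delta_ef(x)=f(x+e)+f(x)$. These operators commute, and $\Delta_e^2=0$.

**Lemma 5.** Let $1\le r=O_q(\log N)$. In polynomial time one can construct a space $X=\mathbb F^m$ of polynomial size, a spread distribution on $X$, vectors $e_{j,0},e_{j,1}$ for $j\in[r]$, and flat polynomials $P_u$ for $u\in\{0,1\}^r$ of degree at most $mQ^{1/4}$, such that
$$\Delta^{u'}P_u\equiv\mathbf 1[u=u'],\qquad\text{where }\Delta^{u}=\textstyle\prod_j\Delta_{e_{j,u_j}}.$$

*Proof.* Choose $m$ so that $M=\kappa m$ is about $C\log N$, for a large constant $C$. The greedy Gilbert–Varshamov construction gives, in polynomial time, an $\mathbb F_q$-linear code of dimension $M$, length $n=O_q(M)$ and distance at least $1-2/q$. Regard the columns $\delta_1,\dots,\delta_n$ of its generator matrix as elements of $X$. A random column times a uniform scalar is spread.

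Let $z_1,\dots,z_L$, with $L=M/4$, be the functions $x_j^{q^i}$ for $j\le m$ and $0\le i<\kappa/4$. They are $\mathbb F_q$-linear and are linearly independent over $\mathbb F$. Let $\mathcal P$ be the space of multilinear polynomials in the $z_a$, graded by degree in $z$. Its members have degree at most $mQ^{1/4}$ in $x$.

Translation by $c\delta_l$, for $c\in\mathbb F_q$, acts on $\mathcal P$ as
$$\prod_a\bigl(1+c\,z_a(\delta_l)\,\partial_a\bigr)=\sum_jc^jD_{l,j}.$$
The operators $D_{l,j}$ commute, and $D_{l,j}$ lowers degree by $j$. The common kernel of those with $j\ge2$ consists of flat functions.

For a graded subspace $U$ and $0<\theta<1$, put $H_U(\theta)=\sum_i\theta^i\dim U_i$. Suppose $U$ is invariant under all the operators. Then so is $U'=U\cap\ker D_{l,j}$, and $\dim U'_i\ge\dim U_i-\dim U_{i-j}$. Hence $H_{U'}(\theta)\ge(1-\theta^j)H_U(\theta)$.

Impose the kernels one at a time and take $\theta=L/(16n)$. The common kernel has dimension at least
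$$(1+\theta)^L\prod_{j\ge2}(1-\theta^j)^n\ \ge\ e^{L\theta/2-4n\theta^2}=e^{L^2/(64n)}=2^{\Omega_q(L)}.$$
For large $C$ this exceeds $(eL/2r)^{2r}$, which bounds the number of monomials of degree less than $2r$. Linear algebra therefore finds a flat $f\in\mathcal P$ of degree at least $2r$ in $z$.

If $f$ has degree $j\ge1$, the degree-$(j-1)$ part of $\Delta_ef$ is $\sum_az_a(e)\,\partial_af_{\rm top}$. This is nonzero for some $e\in X$, since the $z_a$ are independent. So differences can lower the degree one step at a time until a nonzero constant remains.

After scaling, the last $2r$ steps give a flat $P$ and vectors $e_{j,0},e_{j,1}$ with $\prod_j\Delta_{e_{j,0}}\Delta_{e_{j,1}}P\equiv1$. Set $P_u=\prod_j\Delta_{e_{j,1-u_j}}P$. If $u'\ne u$, then $\Delta^{u'}P_u$ contains a repeated difference and vanishes. ∎

## 4. A testable code that is simple on random blocks

For $0\le i\le\rho$, let $\mathcal L_i$ be the $\mathbb F$-span of the functions $c_1^a$ and $c_1^ac_2^{2^i}$ on $\mathbb F_q^2$, where $0\le a\le76$. This space is translation invariant and has dimension $D=154$. Its nonzero members vanish on at most a $77/q$ fraction of points, because $c_2\mapsto c_2^{2^i}$ is a bijection.

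**Proposition 6.** There are absolute constants $s,C$ such that the following can be built from $\varphi$ in polynomial time:

* A space $\Omega=\Omega_1\times\Omega_2$ with $|\Omega|\ge N$ and independent spread vectors $\delta_1\in\Omega_1$, $\delta_2\in\Omega_2$. A *block* through $\omega$ is a map $(c_1,c_2)\mapsto\omega+(c_1\delta_1,c_2\delta_2)$ on $\mathbb F_q^2$.
* A label space $\Lambda=\mathbb F^{3\rho+3}$, and a space $\mathcal L$ of maps $\mathbb F_q^2\to\Lambda$ that is a product of spaces $\mathcal L_i$, one for each coordinate.
* A test for tables $\Pi:\Omega\to\Lambda$. It makes $s$ queries, each uniform on $\Omega$, and checks homogeneous linear equations.
* A random $\mathbb F_2$-linear form $\nu$ on $\Lambda$ such that $\operatorname{bias}(\lambda):=\mathbb E(-1)^{\nu(\lambda)}\in[0,1]$ for all $\lambda$.

They have the following properties.

**(a)** If $\varphi$ is satisfiable, some table $\Pi$ always passes the test, restricts to a member of $\mathcal L$ on every block, and has $\operatorname{bias}(\Pi(\omega))=1/2$ for all but an $8/q$ fraction of $\omega$.

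**(b)** If $\varphi$ is unsatisfiable, every nowhere-zero table $\Pi$ rejected with probability $\varepsilon$ has $\mathbb E_\omega\operatorname{bias}(\Pi(\omega))\le C(\rho\varepsilon+1/q)$.

The proof occupies the rest of this section.

### 4.1 A rank gap

Work with polynomials over $\mathbb F$ in the variables of $\varphi$, modulo $x_i^2=x_i$. Consider the linear functionals $\ell$ on polynomials of degree at most $8\rho$ such that $\ell(fg)=0$ whenever $f$ is the indicator that a given clause is violated and $\deg g\le8\rho-3$. Let $\mathcal S$ be the linear space of the resulting matrices
$$W(I,J)=\ell(x^Ix^J),\qquad |I|,|J|\le4\rho.$$
Evaluation at a satisfying assignment gives $ww^{\mathsf T}\in\mathcal S$, where $w$ is a nonzero 0/1 vector.

**Claim.** If $\varphi$ is unsatisfiable, every nonzero $W\in\mathcal S$ has rank at least $\rho$.

*Proof.* Take a minimal $I$ with $\ell(x^I)\ne0$. Suppose first that $|I|\ge\rho$. Restrict the rows and columns to subsets of $I$ of sizes $\lfloor|I|/2\rfloor$ and $\lceil|I|/2\rceil$. Exactly the complementary pairs have nonzero entries, so the rank is at least $\rho$.

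Now suppose that $|I|<\rho$. Call a subcube *live* if $\ell$ is nonzero on its indicator. Let $g$ be a live subcube of codimension at most $4\rho-3$. For each variable choose $a_i$ so that $g\cap\{x_i=a_i\}$ is live. The assignment $a$ violates some clause. Partition $g$ according to the variables of that clause. If only one part were live, it would agree with $a$ on these variables, but that part is not live. So at least two parts are live.

Start from $x^I$ and split $\rho-1$ times. This gives $\rho$ disjoint live subcubes of codimension at most $4\rho$. On their indicators, the bilinear form $W$ is diagonal and nonsingular. ∎

### 4.2 The main tables and the bias

Apply Lemma 5 to obtain a space $X$ and linearly independent flat polynomials $P_{I,J}$, one for each pair $(I,J)$. Put $F_W=\sum W(I,J)P_{I,J}$.

Let $g_I$ be $P_{I,\emptyset}$ composed with an $\mathbb F_q$-linear map $\mathbb F\to\mathbb F_q$ that fixes 1. The $g_I$ are flat and $\mathbb F_q$-valued. They satisfy the same difference identities, so they are linearly independent over $\mathbb F$.

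For $y=(y_1,y_2)\in X^2$, define linear forms on $\mathcal S$ by
$$\theta_{i,y}(W)=\sum_{I,J}W(I,J)\,g_I(y_1)\,g_J(y_2)^{2^i}\quad(0\le i<\rho),\qquad\theta_{\rho,y}(W)=F_W(y_1).$$
A label will have coordinates $\Phi_0,\dots,\Phi_{\rho-1}$, intended to equal $\theta_{i,y}(W)$. For uniform $\mu\in\mathbb F$ and $\mu'\in\mathbb F_q$, set
$$\nu=\operatorname{Tr}_{\mathbb F/\mathbb F_2}\Bigl(\mu\sum_{i<\rho}\mu'^{\,2^i}\Phi_i\Bigr).$$
The bias of a label is the probability over $\mu'$ that the inner sum vanishes. For the intended values, that sum is
$$\sum_Ig_I(y_1)\,(Ww')_I,\qquad\text{where }w'_J=\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}(\mu'g_J(y_2)).$$

If $W=ww^{\mathsf T}$ and $g=\sum w_Ig_I$, the sum equals $g(y_1)\operatorname{Tr}(\mu'g(y_2))$. By (2), the bias is $1/2$ for all but an $8/q$ fraction of $y$.

Suppose instead that $W$ has rank at least $\rho$. The 0/1 vectors in its kernel form an $\mathbb F_2$-space of codimension at least $\rho$. By (2), every nontrivial character of the random vector $w'$ has mean in $[0,4/q]$. Hence $\Pr[Ww'=0]\le2^{-\rho}+4/q=5/q$. Applying (2) to $y_1$ gives
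$$\mathbb E_y\operatorname{bias}\le9/q.\tag{3}$$

### 4.3 A sum-check made of translations

Let $\mathcal M$ be the span of all translates of the $P_{I,J}$. By taking left inverses of injective linear maps, find $h_u\in\mathcal M$ and $W_u\in\mathcal S$, for $u\in X$, such that
$$f=\sum_uf(u)h_u\quad(f\in\mathcal M),\qquad W=\sum_uF_W(u)W_u\quad(W\in\mathcal S).$$
Put $K_u(x)=\sum_vh_u(x+v)W_v\in\mathcal S$. Apply the first identity to $f=F_W(x+\cdot)$ at the points $x+v$, and then apply the second. This gives
$$\sum_uF_W(x+u)K_u(x)=W\qquad\text{for every }x.\tag{4}$$

Let $b_1,\dots,b_r$ be an $\mathbb F_2$-basis of $X$, and use it to identify $X$ with $\{0,1\}^r$. Apply Lemma 5 again with this $r$, obtaining a space $Z$, vectors $e_{j,0},e_{j,1}$ and polynomials $P'_u$. On $\Gamma=X\times Z=\mathbb F^{m_0}$ define
$$K(x,z)=\sum_uK_u(x+u)P'_u(z).$$
For any $F:X\to\mathbb F$, define $\mathcal S$-valued functions by $H_0^F(x,z)=F(x)K(x,z)$ and
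$$H_j^F(x,z)=\Delta_{e_{j,0}}H_{j-1}^F(x,z)+\Delta_{e_{j,1}}H_{j-1}^F(x+b_j,z),\tag{5}$$
where the differences act on $z$. Expanding gives
$$H_r^F(x,z)=\sum_u\Delta^uH_0^F(x+u,z)=\sum_uF(x+u)K_u(x).$$
By (4), $H_r^{F_W}\equiv W$. For $\gamma=(x,z)$, collect the scalar values as
$$G^F_{i,y}(\gamma)=\bigl(F(x),\ \theta_{i,y}H_0^F(\gamma),\dots,\theta_{i,y}H_r^F(\gamma)\bigr),$$
with entries numbered $-1,0,\dots,r$. For $F=F_W$, all entries have degree at most $D_0=2m_0Q^{1/4}$ in $\gamma$.

### 4.4 Local views

The recurrence (5) uses $3r$ offsets besides 0. Choose a curve $\mathcal C:\mathbb F\to\Gamma$ of degree at most $3r+m_0$ through these offsets and through a basis of $\Gamma$. Put $\sigma(\xi,\zeta)=\xi\,\mathcal C(\zeta)$.

The curve lies in no linear hyperplane. So every nontrivial additive character of $\sigma(p)$, for uniform $p\in\mathbb F^2$, has mean at most $(3r+m_0)/Q$ in absolute value. Since $r,m_0=O_q(\log N)$, (T1) applies to these directions with degree $D_0$.

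A *view* is a map $v:\mathbb F^2\to\mathbb F^{r+2}$ with two properties:

* Its entries have degree at most $D_0$ in $\xi$ and at most $(3r+m_0)D_0$ in $\zeta$.
* Its entries $0,\dots,r$ satisfy the $r$ equations (5), reading the base point at $(0,0)$ and each offset at a fixed $\sigma$-preimage.

The views form a linear space $\mathcal V$. It contains the honest views $v_{i,y,\gamma}=G^{F_W}_{i,y}(\gamma+\sigma(\cdot))$.

We encode views so that a constant number of queries can read them. Let $n=\lceil\log^{1/3}N\rceil$. Pad each view with zeros to a tensor indexed by $[n]^{36}$. The first 32 indices specify $p\in\mathbb F^2$, and the last four specify the entry. Let $R$ be a square matrix whose kernel is the padded space $\mathcal V$.

Let $\alpha,\alpha',\beta$ be 36-tuples of vectors in $\mathbb F^n$, and let $A$ be a 36-tuple of $n\times n$ matrices. Write $\alpha_{\mathbf i}=\prod_l\alpha_l[i_l]$ and $A_{\mathbf{ij}}=\prod_lA_l[i_l,j_l]$. Define
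$$\hat v(\alpha)=\sum v_{\mathbf i}\alpha_{\mathbf i},\qquad T_v(A,\beta)=\sum v_{\mathbf i}R_{\mathbf{kj}}A_{\mathbf{ij}}\beta_{\mathbf k}.$$
These forms are linear in each vector or matrix argument. For $v\in\mathcal V$, the form $T=T_v$ satisfies
$$T\bigl((\alpha_l\alpha_l'^{\mathsf T})_l,\beta\bigr)=\hat v(\alpha)\sum R_{\mathbf{kj}}\alpha'_{\mathbf j}\beta_{\mathbf k},\qquad T(\mathrm{Id},\dots,\mathrm{Id},\beta)=0.\tag{6}$$
Conversely, suppose multilinear forms $\hat v,T$ satisfy (6). The first identity forces $T=T_v$, since rank-one matrices span. The second then forces $Rv=0$.

### 4.5 The table and its test

Let $\Omega$ consist of all tuples $(x,z,y_1,y_2,\alpha,A,\beta)$. It has polynomial size because $Q^{O(n^2)}\le N$. The coordinate $y_2$ forms $\Omega_2$, and the others form $\Omega_1$. Directions are chosen independently: from Lemma 5 for $x,z,y_1,y_2$, and uniformly for $\alpha,A,\beta$. The honest label is
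$$\Bigl(F_W(x),\ \bigl(\theta_{i,y}(W)\bigr)_{i<\rho},\ \bigl(\hat v_{i,y,\gamma}(\alpha)\bigr)_{i\le\rho},\ \bigl(T_{v_{i,y,\gamma}}(A,\beta)\bigr)_{i\le\rho}\Bigr).$$

On a block, $H_j^{F_W}$ has degree at most 3 in $c_1$, being a sum of translates of $F_WK$. The form $\theta_{i,y}$ adds one to this degree and contributes a factor in $\operatorname{span}(1,c_2^{2^i})$. The variables $\alpha,A,\beta$ add at most 72. So every coordinate with index $i$ lies in $\mathcal L_i$, and $F_W$ lies in $\mathcal L_0$. This defines $\mathcal L$.

In an arbitrary table, call the first two parts $F$ and $\Phi$, and write $\Phi_\rho(y)=F(y_1)$. Call the last two parts, for fixed $(i,y,\gamma)$, the *inner tables*. To *read* an inner table at a point, query 73 other points of a random line through it and interpolate.

The test chooses $y,\gamma$ uniformly and performs the following checks. The same queries serve all $i$, and unused coordinates of a query are uniform.

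1. Each of the four parts is unchanged when the variables on which it should not depend are resampled.
2. The inner tables pass (T2) with degree 72. When read at random arguments, they satisfy (6). Multiplying their vector and matrix arguments by independent random scalars multiplies the value read by the product of the scalars.
3. For uniform $p$, we have $v_{i,y,\gamma}(p)=v_{i,y,\gamma+\sigma(p)}(0)$. To check this, read both forms $\hat v$ with the appropriate unit vectors as the first 32 arguments and common random vectors as the last four.
4. The entries $-1,0,r$ of $v_{i,y,\gamma}(0)$, read at unit vectors, equal $F(x)$, $F(x)\,\theta_{i,y}K(\gamma)$ and $\Phi_i(y)$, respectively.

The checks are linear, every query is uniform, and the number of queries is an absolute constant. The honest table for $W=ww^{\mathsf T}$ always passes. This proves (a).

### 4.6 Soundness

We may assume that $\rho\varepsilon$ is below a small absolute constant. By check 1, changing an $O(\varepsilon)$ fraction of labels makes each part depend only on its own variables. Since queries are uniform, the rejection probability remains $O(\varepsilon)$. Fix $i$.

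*Decoding the views.* Consider a pair $(y,\gamma)$ whose conditional rejection probability is below a small constant. By (T2), its inner tables are close to polynomials of degree at most 72. By Schwartz–Zippel, these satisfy the identities of check 2 exactly. Thus they encode a view $v_{y,\gamma}\in\mathcal V$. For other pairs put $v_{y,\gamma}=0$.

The inner tables are on average $O(\varepsilon)$-close to the encodings of these views. The equalities in checks 3 and 4 therefore hold for the decoded views with probability $1-O(\varepsilon)$. Here we use that check 3 detects unequal vectors with probability at least $1/2$.

*Decoding global polynomials.* Let $\varepsilon_y$ be the failure probability of these equalities given $y$. Call $y$ *good* if $\varepsilon_y$ is below a small constant. All but an $O(\varepsilon)$ fraction of $y$ are good. Put $G_y(\gamma)=v_{y,\gamma}(0)$.

Let $y$ be good. By check 3 and (T1), every linear combination of the entries of $G_y$ is $4\varepsilon_y$-close to a polynomial of degree at most $m_0D_0$. Distinct such polynomials have distance $1-o(1)$, so decoding commutes with linear combinations. The error patterns therefore form a vector space in which every member has weight at most $4\varepsilon_y$. Considering a random member shows that their joint support has density at most $8\varepsilon_y$. Thus $G_y$ is $8\varepsilon_y$-close to a polynomial map $\tilde G_y$.

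For all but an $O(\varepsilon_y)$ fraction of $\gamma$, the view $v_{y,\gamma}$ agrees with $\tilde G_y(\gamma+\sigma(\cdot))$ on at least half of $\mathbb F^2$. Both have degree $O_q(Q^{1/4}\log^3N)=o(Q)$, so they are equal. Hence $\tilde G_y$ satisfies (5) at most points, and therefore everywhere.

Choose $y$ with $\varepsilon_y=O(\varepsilon)$ and fix a suitable $z$. Entry $-1$ of check 4 shows that $F$ is $O(\varepsilon)$-close to a polynomial $\tilde F$ of degree at most $m_0D_0$. This polynomial is unique, so it does not depend on $i$. For every good $y$, check 4 and Schwartz–Zippel identify entries $-1$ and $0$ of $\tilde G_y$. The recurrence then gives $\tilde G_y=G^{\tilde F}_{i,y}$.

*Conclusion.* Take a union bound over $i$. With probability $1-O(\rho\varepsilon)$ over $(y,\gamma)$, for all $i$ the decoded view is $G_{i,y}^{\tilde F}(\gamma+\sigma(\cdot))$, and $\Phi_i(y)=\theta_{i,y}H_r^{\tilde F}(\gamma)$.

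Fix a suitable $\gamma$ and put $W=H_r^{\tilde F}(\gamma)\in\mathcal S$. For all but an $O(\rho\varepsilon)$ fraction of $y$, we have $\Phi_i(y)=\theta_{i,y}(W)$ for every $i\le\rho$.

If $W=0$, the case $i=\rho$ gives $\tilde F=0$. Then the whole table is $O(\rho\varepsilon)$-close to zero, which is impossible for a nowhere-zero table. So $W\neq0$, and the rank claim and (3) prove (b). ∎

## 5. Proof of Theorem 3

Use Proposition 6 with a large $\rho$. Set $t=\rho^6$ and $d=(s+1)(2D+1)$. The constant $d$ does not depend on $\rho$. In this section, $o(1)$ is a quantity that becomes arbitrarily small when $\rho$ is large and $N$ is large in terms of $\rho$. In particular, $t/q=o(1)$.

Let $\Lambda^*$ be the $\mathbb F_2$-dual of $\Lambda$. Let $V$ consist of the $t$-element subsets of $\Omega\times(\Lambda^*)^k$. It is important that these subsets are unordered.

### The hyperedges

1. Sample $t$ independent runs of the test. For $1\le j\le s$, let $\omega^j\in\Omega^t$ list their $j$-th queries. Choose independent uniform $j_\tau\in[s]$, and put $\omega^0_\tau=\omega_\tau^{j_\tau}$ for $\tau\in[t]$.
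2. For each $j\in\{0,\dots,s\}$, choose independent blocks through the coordinates of $\omega^j$. Together they form a map $B_j:\mathbb F_q^2\to\Omega^t$ with $B_j(0)=\omega^j$. Choose independent uniform points $c_{j,l}\in\mathbb F_q^2$ for $l\le2D+1$. The pairs $(j,l)$ are the $d$ *positions*, and those with the same $j$ form a *group*.
3. Let $\mathcal K$ be the space of tuples $\Psi=(\Psi_0,\dots,\Psi_s)$, with $\Psi_j\in\mathcal L^t$, such that $\Psi_1(0),\dots,\Psi_s(0)$ pass all $t$ tests and $\Psi_0(0)_\tau=\Psi_{j_\tau}(0)_\tau$ for all $\tau$.
4. Independently $k$ times, choose a uniform $\tau\in[t]$ and a form $\nu$. Then choose forms $a_{j,l}\in(\Lambda^*)^t$ uniformly subject to
$$\sum_{j,l}a_{j,l}\bigl(\Psi_j(c_{j,l})\bigr)=\nu\bigl(\Psi_0(0)_\tau\bigr)\quad\text{for all }\Psi\in\mathcal K.$$
5. The vertex in position $(j,l)$ consists of the $t$ coordinates of $B_j(c_{j,l})$, each paired with the corresponding coordinates of the $k$ copies of $a_{j,l}$.

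Call the points *generic* if, in each group, any $D$ of them determine a member of $\mathcal L$. While a nonzero member of $\mathcal L_i$ vanishes on the points chosen so far, the next point lowers the dimension of such members except with probability $77/q$. So the points are generic with probability $1-O(\rho/q)$.

For generic points the system in step 4 is solvable. For other points, choose all the forms uniformly. If step 5 produces a repeated element, which has probability $o(1)$, use an independent uniform vertex in that position. Enumerating all choices with the appropriate multiplicities gives $E$ in polynomial time.

Put $\beta(\Psi)=\mathbb E_\tau\operatorname{bias}(\Psi_0(0)_\tau)\in[0,1]$. For generic points and $x\in(\Lambda^t)^d$, one copy of step 4 satisfies
$$\mathbb E(-1)^{a(x)}=\begin{cases}\beta(\Psi)&\text{if }x=(\Psi_j(c_{j,l}))_{j,l}\text{ for some }\Psi\in\mathcal K,\\0&\text{otherwise.}\end{cases}\tag{7}$$
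No such nonzero evaluation vector is supported on one position. Hence every vertex is uniform on $V$.

### Completeness

Take $\Pi$ from Proposition 6(a) and define
$$\pi_i(v)=\sum_{(\omega,a^1,\dots,a^k)\in v}a^i(\Pi(\omega)).$$
With probability $1-o(1)$, the points are generic, every $j\in[s]$ occurs among the $j_\tau$, and all labels at coordinates of $\omega^j$ and $B_j(c_{j,l})$ have bias $1/2$. These labels are then nonzero. Fix such an outcome of steps 1 and 2. The $k$ copies are now independent.

To compute the Fourier coefficient of a set $I$ of positions, apply (7) to the vector with honest labels on $I$ and zeros elsewhere. Suppose this vector comes from $\Psi\in\mathcal K$. Each $\Psi_j$ agrees at $D$ or more points with either $0$ or $\Pi\circ B_j$, and so equals that function. Thus $I$ is a union of groups. The equations $\Psi_0(0)_\tau=\Psi_{j_\tau}(0)_\tau$ force $I$ to contain all groups or none.

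So the only nonzero coefficients are 1 for the empty set and $1/2$ for the full set. These are the coefficients of $\mathcal D$.

### Soundness

Index the given functions by positions. Regard each as a symmetric function of ordered $t$-tuples, equal to its mean on tuples with repeats. For $\omega\in\Omega^t$ and $x\in(\Lambda^t)^k$, let $\hat f_{j,l}(\omega;x)$ be its Fourier coefficient in the variables $a$.

For generic points, (7) shows that the expectation of $\prod f_{j,l}$ over steps 4 and 5 is
$$\sum_{\Psi^1,\dots,\Psi^k\in\mathcal K}\ \prod_i\beta(\Psi^i)\prod_{j,l}\hat f_{j,l}\Bigl(B_j(c_{j,l});\bigl(\Psi^i_j(c_{j,l})\bigr)_i\Bigr).\tag{8}$$

**The zero term.** Given the blocks, the points are independent. Inequality (1) holds for the blocks $B_j$ by the same proof. So the block average of $\hat f_{j,l}(\cdot\,;0)$ is within $\sqrt{3/q}$ of $\mathbb Ef_{j,l}$ in $L^2$. The zero term therefore has expectation $\prod\mathbb Ef_{j,l}+o(1)$.

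**Small terms.** Put $\alpha=\eta/(2d+2)$. Given any position, choose two disjoint sets of other positions, each containing $D$ points of every group. Either set determines $(\Psi^1,\dots,\Psi^k)$. By Cauchy–Schwarz and Parseval, the absolute products of the coefficients on these two sets sum to at most 1. All other factors have absolute value at most 1. Hence the terms of (8) with some factor below $\alpha$ in absolute value contribute at most $(d+1)\alpha$. Also, the absolute values of all terms sum to at most 1.

**The remaining terms.** Let $\operatorname{List}(\omega)\subseteq\Lambda^t$ contain the $k$ components of every $x$ with $|\hat f_{j,l}(\omega;x)|\ge\alpha$ for some position. Its size is at most $L=dk/\alpha^2$. Permuting the coordinates of $\omega$ permutes the coordinates of the list elements in the same way.

Call $\psi\in\mathcal L^t$ a *candidate* for group $j$ if $\psi(c_{j,l})\in\operatorname{List}(B_j(c_{j,l}))$ for all $l$. For generic points there are at most $L^D$ candidates per group.

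Let $\mathcal E$ be the event that the points are generic and some nonzero $\Psi\in\mathcal K$ consists of candidates and has $\beta(\Psi)\ge\alpha$. A remaining term can exist only on $\mathcal E$. So it suffices to prove $\Pr[\mathcal E]=o(1)$.

**Claim A.** With probability $1-o(1)$, every nonzero candidate $\psi$ has $\psi(0)_\tau\ne0$ for all $\tau$.

*Proof.* Fix a group. Since $\mathcal L$ is translation invariant and $\omega^j$ is uniform, a random shift of parameters lets us treat 0 as a further independent uniform point $c_0$ of a random block $B$.

Condition on $B$ and on the first $D$ points, assuming that they determine members of $\mathcal L$. This leaves at most $L^D$ possible candidates. Except with probability $O(tL^D/q)=o(1)$, each such $\psi$ has the same support $S=\{\tau:\psi_\tau\not\equiv0\}$ at the three points $c_0,c_{D+1},c_{D+2}$.

Let $\mu_S$ be the density of the set of $\omega$ whose list contains an element with support $S$. We have $\sum_S\mu_S\le L$. By symmetry, $\mu_S$ depends only on $|S|$, so $\mu_S\le L/t$ when $0<|S|<t$.

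A candidate with such a support puts both $B(c_{D+1})$ and $B(c_{D+2})$ in the set belonging to $S$. By (1), this has probability at most
$$\sum_{0<|S|<t}\bigl(\mu_S^2+3\mu_S/q\bigr)\le L^2/t+3L/q=o(1).\qquad∎$$

Consider the following game. The first player receives $\rho$ independent runs of the test and must give labels that pass them. The second player receives one random query of each run and gives nonzero labels. They win if their labels agree and at least one of the second player's labels has bias at least $\alpha/2$.

**Claim B.** This game has value at most $1-\Omega(\alpha/\rho^2)$.

*Proof.* Take deterministic strategies that lose with probability $\varepsilon\le1/2$. Fix an index $\tau\le\rho$. Once the second player's other questions are fixed, the $\tau$-th answer defines a nowhere-zero table. If this table fails run $\tau$, the players lose with probability at least $1/s$ over the choice of query. So its average rejection probability is at most $s\varepsilon$.

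Apply Proposition 6(b) and sum over $\tau$. This gives $\alpha/4\le\rho C(\rho s\varepsilon+1/q)$, which proves the claim for large $\rho$. ∎

By (T3), the $\rho^5$-fold repetition has value $e^{-\Omega(\alpha^2\rho)}$. It involves exactly $t$ runs.

Consider the following strategy for it. The players apply a shared random permutation to the runs. The first player samples the blocks and points of groups $1,\dots,s$, and the second samples those of group 0. For each group, the responsible player picks a random candidate and answers with its value at 0.

On $\mathcal E$, they pick a fixed witness $\Psi$ with probability at least $L^{-D(s+1)}$. Outside an event of probability $o(1)$, Claim A applies and every $j$ occurs among the $j_\tau$. Then $\Psi\ne0$ forces $\Psi_0\ne0$, so all the second player's labels are nonzero.

Since $\beta(\Psi)\ge\alpha$, at least an $\alpha/2$ fraction of these labels have bias at least $\alpha/2$. The permutation is independent of the permuted questions. It therefore places such a label in every repetition, except with probability $\rho^5e^{-\alpha\rho/2}\le1/2$. Hence
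$$\Pr[\mathcal E]\le o(1)+2L^{D(s+1)}e^{-\Omega(\alpha^2\rho)}=o(1).$$
This proves Theorem 3. ∎

## 6. Proof of Theorem 1

A *rectangle* is an all-ones submatrix.

**Lemma 7.** For every integer $K\ge1$ there is a $w$ such that, for every sufficiently large constant $T$, one can construct from $\varphi$ in polynomial time a square 0/1 matrix $M$ with an $O_{K,T}(1/N)$ fraction of zeros and the following properties.

1. Some distribution on rectangles covers each 1-entry with probability at least $2^{-wT}$.
2. If $\varphi$ is satisfiable, $16^T$ rectangles cover all but a $2^{-2^T}$ fraction of the entries.
3. If $\varphi$ is unsatisfiable, every rectangle has a side of density at most $2^{-KT}$.

*Proof.* Put $p=2^{-\ell}$, $\gamma=(3/2)^\ell p^d$ and $m=\lceil1/\gamma\rceil$. Choose $\ell$ so large that $Kp\le1/2$ and $m(Kp)^d\le2^{-K-1}$. Put $t=T/p$. Apply Theorem 3 with $k=\ell\,16^T$ and sufficiently small $\eta$.

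A row is a sequence of $t$ vertices. A column consists of $T$ lists of $m$ hyperedges each. An entry is 1 if every list contains a hyperedge disjoint from the row. Duplicate rows and columns uniformly to make the matrix square. The fraction of zeros is at most $Tdt/|V|$.

Every $Z\subseteq V$ defines a rectangle. Its rows are those avoiding $Z$, and its columns are those in which every list has a hyperedge inside $Z$. A uniformly random $Z$ proves property 1 with $w=2^\ell+d$.

For property 2, split $\pi_1,\dots,\pi_k$ into $16^T$ groups of size $\ell$, and let $Z$ range over their common zero sets. For a random entry, up to total variation $(t+mT)\eta$, the events of lying in these rectangles are independent. Each has probability
$$(1-p)^t\bigl(1-(1-\gamma)^m\bigr)^T\ge4^{-T}2^{-T}.$$
So the uncovered fraction is at most $e^{-2^T}+(t+mT)\eta\le2^{-2^T}$.

For property 3, let $A\times B$ be a rectangle. Call a sequence of $m$ vertices *winning* if one row of $A$ contains all of them. Call a shorter sequence winning if at most a $Kp$ fraction of its one-vertex extensions are losing, that is, not winning.

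Suppose the empty sequence is losing. Scan a random row, keeping each vertex that leaves the kept sequence losing. Each vertex is kept with conditional probability at least $Kp$, until $m$ have been kept. A row of $A$ cannot yield $m$ kept vertices. So the density of $A$ is at most
$$\Pr[\operatorname{Bin}(t,Kp)<m]\le(2t)^me^{-KT}\le2^{-KT}$$
for large $T$.

Suppose the empty sequence is winning. Scan a random list, choosing from each hyperedge a vertex that keeps the sequence winning. By Theorem 3, each step fails with probability at most $(Kp)^d+\eta$. If no step fails, some row of $A$ meets every hyperedge of the list, and the list occurs in no column of $B$. So $B$ has density at most $\bigl(m((Kp)^d+\eta)\bigr)^T\le2^{-KT}$. ∎

**Lemma 8.** For every $\varepsilon>0$ there is a $C$ with the following property. For each fixed $h\ge2$ and large $N_0$, one can construct in polynomial time an integer $n\ge N_0$ and maps $f_j,g_j:[n]\to\mathbb Z_{N_0}$, for $j\le J=\lceil C\log n/h\rceil$. Whenever $|X|,|Y|\ge n^\varepsilon$, some $j$ has $|f_j(X)|,|g_j(Y)|>2^{-h}N_0$.

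*Proof.* Take $c$ from (T4), and apply (T5) with $\alpha=1/(5c)$. Choose $n$ to be a power of two, polynomial in $N_0$, such that on inputs of $\log n$ bits the output length $m$ is at least $40c\log N_0$.

Interpret an $m$-bit string as a walk of $J_1=\lfloor m/(ch)\rfloor$ steps from 0 in the expander on $\mathbb Z_{N_0}$. Suppose a set of strings has image of density at most $2^{-h}$ in at least half of the positions. By (T4), its size is at most
$$N_0\,2^m\,2^{-(h-1)J_1/2}<2^{(1-\alpha)m}.$$

So, under some condenser map, $X$ has image of density greater than $2^{-h}$ in more than half of the positions. The same holds for $Y$, and one position serves both. Index the pairs $(f_j,g_j)$ by two condenser maps and a position. There are $O_\varepsilon(\log n/h)$ pairs, and we repeat some to reach exactly $J$. ∎

*Proof of Theorem 1.* Take $C$ from Lemma 8 and put $K=\lceil7C/\varepsilon\rceil$. Apply Lemma 7 with large $T$, indexing the rows and columns of $M$ by $\mathbb Z_{N_0}$. Apply Lemma 8 with $h=KT$.

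Take the expander (T4) on $\mathbb Z_{N_0}^2$ with parameter $2^T$. For every walk $(a_j,b_j)_{j\le J}$, form the bipartite graph in which $x,y\in[n]$ are adjacent if
$$M\bigl(f_j(x)+a_j,\ g_j(y)+b_j\bigr)=1\quad\text{for all }j.$$
There are polynomially many walks. Output the graphs that have at least $n^2/2$ edges.

Suppose $\varphi$ is unsatisfiable. By Lemma 8, a biclique with both sides of size at least $n^\varepsilon$ would give a rectangle of $M$ with both sides of density greater than $2^{-KT}$. This contradicts Lemma 7(3).

Suppose $\varphi$ is satisfiable. Call $j$ *bad* for $(x,y)$ if the corresponding entry lies outside the rectangles of Lemma 7(2). For a random walk, the probability that a given pair has at least $J/(wT)$ bad indices is at most
$$2^J\,2^{-(2^T-1)J/(wT)}\le n^{-3}$$
when $T$ is large. The expected fraction of non-edges is $O(J/N)=o(1)$. So in some output graph every pair has fewer than $J/(wT)$ bad indices.

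For each $j$ independently, choose a rectangle of $M$ as follows. With probability $1/2$, choose uniformly among those of Lemma 7(2). Otherwise use the distribution of Lemma 7(1). The pairs whose entries lie in all $J$ chosen rectangles form a biclique. It contains any given edge with probability at least
$$2^{-J}\,16^{-TJ}\,2^{-J}\ge2^{-6TJ}\ge2^{-6T}n^{-6\varepsilon/7}.$$
Hence $\lfloor n^\varepsilon\rfloor$ independent samples cover all edges with positive probability. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Apply Theorem 1 and put $r=n^\varepsilon$. Direct all edges from left to right.

In the satisfiable case, some graph is a union of at most $r$ bicliques. It has a DAG compression and a rectifier network of size at most $(2n+1)r$. One of the bicliques has at least $n^2/(2r)$ edges, and hence both of its sides have size at least $n/(2r)$.

In the unsatisfiable case, every biclique has a side smaller than $r$ and has at most $nr$ edges. By Nechiporuk's bound (see [4]), every rectifier network has size $\Omega(n^2/r^2)$. The same argument applies to DAG compressions, as follows.

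Call a node *large* if its cluster has size at least $r$. Let an edge $(x,y)$ be represented by the compression edge $(u,v)$. If neither $u$ nor $v$ is large, charge the edge to $(u,v)$. Each compression edge receives at most $r^2$ charges.

If $u$ is large, follow a path from $u$ to $x$. Charge the edge to the arc $(u',u'')$ on this path for which $u'$ is large and $u''$ is not. Given this arc, there are fewer than $r$ choices for $x\in C(u'')$. There are also fewer than $r$ choices for $y$, since $y$ is a common neighbor of $C(u')$. The case of a large $v$ is symmetric. Thus each arc receives at most $2r^2$ charges, and the size is at least $n^2/(4r^2)$.

All four gaps are $\Omega(n^{1-3\varepsilon})$. Running a better approximation algorithm on every graph in the list would decide satisfiability. Since $\varepsilon$ is arbitrary, the corollary follows. ∎

*Proof of Corollary 4.* Apply Theorem 3 with $k=\ell$ large and $\eta$ small. Put $p=2^{-\ell}$ and $\gamma=(3/2)^\ell p^d$. Form the bipartite graph between $V\times[d]$ and $E$ that joins $(v,j)$ to $e$ when $v$ is the $j$-th vertex of $e$.

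Replace vertices by twins, uniformly on each side, so that a $p$ fraction of the left side has some integer size $U$ and a $\gamma$ fraction of the right side has size $2dU$. Ask for the densest subgraph on $(2d+1)U$ vertices. Normalize edge counts so that the whole graph has weight $d$.

If $\varphi$ is satisfiable, let $Z$ be the common zero set of the $\pi_i$. Take $Z\times[d]$ and the hyperedges inside $Z$, and adjust the size. The weight tends to $d\gamma$ as $\eta\to0$.

If $\varphi$ is unsatisfiable, let $f_j(v)$ and $g(e)$ be the fractions of twins chosen. Then $\mathbb Ef_j\le d(2d+1)p$ and $\mathbb Eg\le(1+\frac1{2d})\gamma$. Since $\sum_jf_j\le d-1+\prod_jf_j$, the weight is at most
$$(d-\tfrac12)\gamma+\bigl(d(2d+1)p\bigr)^d+\eta\le(d-\tfrac13)\gamma$$
for large $\ell$ and small $\eta$. This is a constant gap. ∎
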